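\documentclass[10pt,reqno,oneside]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rem}[theo]{Remark}
\renewcommand{\d}{{\mathrm d}}
\renewcommand{\O}{\mathcal O}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\F}{\mathcal F}
\newcommand{\cS}{\mathcal S}

\begin{document}

\title[Counting statistics of the Heisenberg antiferromagnet]{On the counting statistics of the Heisenberg antiferromagnet in a varying external potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N_m$ count the down spins on $m$ consecutive sites in the ground state of the infinite XXZ chain, $0<\Delta\le1$. The generating function $\mathbb E\,e^{-2vN_m}$ is an interacting counterpart of the sine kernel determinant studied by Dyson and by Bothner, Deift, Its and Krasovsky. We find its asymptotics, up to a factor $1+o(1)$, as $m,v\to\infty$ with $\kappa=v/m$ in a compact subset of $(0,\kappa_c)$, and also near and above the critical line $\kappa=\kappa_c$. The Gaussian rate is given by an explicit equilibrium problem, the power of $m$ depends on the interaction, and the oscillations are described by a Jacobi theta function. We also obtain sharp large deviation asymptotics for the magnetization of a block.
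\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $\mathbb P$ be the law of the spins $\sigma^z_j$ in the ground state of the infinite chain
\[
 \sum_j\big(\sigma^x_j\sigma^x_{j+1}+\sigma^y_j\sigma^y_{j+1}+\Delta\,\sigma^z_j\sigma^z_{j+1}\big),\qquad \Delta=\cos\zeta,\quad 0\le\zeta<\frac\pi2 .
\]
The value $\zeta=0$ is the isotropic Heisenberg antiferromagnet. Let $N_m$ be the number of down spins on the sites $1,\dots,m$, and consider
\[
 D_m(v)=\mathbb E\,e^{-2vN_m}=\sum_{p=0}^me^{-2vp}P_m(p),\qquad P_m(p)=\mathbb P(N_m=p),\qquad \kappa=\frac vm .
\]
The down spins form a gas of lattice fermions with interaction $\Delta$, and the potential $2v>0$ expels them from the block.

At $\Delta=0$ the fermions are free and $D_m(v)$ is a Toeplitz determinant. Its continuum version is $\det(I-(1-e^{-2v})K_s)$, where $K_s$ is the sine kernel operator on $(-1,1)$. Dyson \cite{Dy} analyzed this determinant heuristically for $v$ proportional to $s$. Bothner, Deift, Its and Krasovsky \cite{BDIK} then proved that for $\delta\le v/s\le1-\delta$ its logarithm is the sum of an explicit term of order $s^2$, the term $-\frac13\ln s$, the logarithm of a theta function, and a bounded correction. They also found a family of Stokes lines near $v=s$. The results for all $v\ge0$ are reviewed in \cite{BDIK2}.

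For $\Delta\neq0$ no such determinant is available, and earlier work concerns the two ends of the transition. For fixed $v$, bosonization predicts
\begin{equation}\label{LL}
 \ln D_m(v)\approx-vm+\frac{v^2}{\pi(\pi-\zeta)}\ln m .
\end{equation}
For $v=\infty$ one obtains the emptiness formation probability $P_m(0)$. Kitanine, Maillet, Slavnov and Terras computed it exactly at $\Delta=\frac12$ \cite{KMST0}, and found its Gaussian rate in general by a formal saddle point argument \cite{KMST1}. Korepin, Lukyanov, Nishiyama and Shiroishi \cite{KLNS} conjectured that
\begin{equation}\label{KLNS}
 P_m(0)\sim A\,m^{-\gamma}C^{-m^2},\qquad \gamma=\frac1{12}+\frac{\zeta^2}{3\pi(\pi-\zeta)},
\end{equation}
with an explicit $C$. Crawford, Ng and Starr \cite{CNS} proved that $-\ln P_m(0)$ has order $m^2$; see also \cite{AK} for a hydrodynamic approach to emptiness formation. We know of no earlier formula, even a conjectural one, for $0<\kappa<\infty$. This region is the subject of the paper.

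Write $\hat f(k)=\int f(x)e^{-ikx}\d x$ and $L=\pi/\zeta\in(2,\infty]$. The density of Bethe roots and the kernel of its integral equation are
\[
 \rho_0(x)=\frac1{2\cosh\pi x},\qquad \hat K(k)=\frac{\sinh((L-2)k/2)}{\sinh(Lk/2)}\quad\big(=e^{-|k|}\ \text{if}\ \zeta=0\big).
\]
Define a kernel $W$ and a free energy $\F$ by
\begin{equation}\label{var}
 \hat W(k)=\frac{2\pi\tanh k}{k}\big(1+\hat K(k)\big),\qquad
 \F(\kappa)=\min_{\rho\ge0}\Big\{\tfrac12\big\langle\rho-\rho_0,W*(\rho-\rho_0)\big\rangle+2\kappa\int\rho\Big\},
\end{equation}
and set
\[
 \kappa_c=\tfrac12W*\rho_0(0)=\int_0^\infty\frac{\tanh k}{k}\,\frac{\sinh((L-1)k/2)}{\sinh(Lk/2)}\,\d k .
\]
For $\zeta=0$ this is $\ln\big(\Gamma^2(\frac18)/8\Gamma^2(\frac58)\big)\approx1.238$. We show in Section \ref{eq} that for $0<\kappa<\kappa_c$ the minimizer $\rho$ is supported on an interval $[-Q,Q]$, and that its mass $V=V(\kappa)$ decreases continuously from $\frac12$ to $0$. Let
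\begin{equation}\label{tau}
 \tau(\kappa)=2\pi i\Big/\inf\Big\{\langle\eta,W*\eta\rangle:\ \eta\in C_c\big((-Q,Q);\R\big),\ \int\eta=1\Big\},
\end{equation}
and let $\theta_3(z|\tau)=\sum_{k\in\mathbb Z}e^{\pi ik^2\tau+2\pi ikz}$.

\begin{theo}\label{theo1}
Let $0<\Delta\le1$ and let $\gamma$ be as in \eqref{KLNS}. There is a continuous function $B>0$ on $(0,\kappa_c)$ such that, as $m\to\infty$,
\begin{equation}\label{main}
 D_m(v)=B(\kappa)\,m^{-\gamma-\frac1{12}}\,\theta_3\big(mV(\kappa)\,\big|\,\tau(\kappa)\big)\,e^{-m^2\F(\kappa)}\big(1+o(1)\big),
\end{equation}
uniformly for $\delta\le\kappa\le\kappa_c-\delta$ with any fixed $\delta>0$. If $p=mV(\kappa)$ is an integer, then with the same uniformity
\begin{equation}\label{local}
 P_m(p)=P_m(m-p)=\frac{B(\kappa)}{\sqrt{-i\tau(\kappa)}}\,m^{-\gamma-\frac1{12}}\,e^{2vp-m^2\F(\kappa)}\big(1+o(1)\big).
\end{equation}
\end{theo}

\begin{rem}
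The exponent $\gamma+\frac1{12}$ equals $\frac16$ for the isotropic chain and tends to the value $\frac13$ of \cite{BDIK} as $\Delta\downarrow0$. The function $B$ is given in \eqref{B} up to one constant $A=A(\zeta)>0$, which we do not evaluate.
\end{rem}

\begin{rem}
We have $\kappa-\F(\kappa)=\max\{2\kappa\int u-\frac12\langle u,W*u\rangle\}$ over $0\le u\le\rho_0$, and $\hat W(0)=4(\pi-\zeta)$. As $\kappa\downarrow0$, only $|x|\le\frac1\pi\ln\frac1\kappa$ contributes to leading order, and $\kappa-\F(\kappa)\sim\frac{\kappa^2}{\pi(\pi-\zeta)}\ln\frac1\kappa$. This matches \eqref{LL}.
\end{rem}

The Stokes lines of \cite{BDIK} also survive the interaction. Set $\lambda=-(W*\rho_0)''(0)\lim_{x\to0}x^2e^{W(x)}$.

\begin{theo}\label{theo2}
Let $0<\Delta\le1$, $b\ge0$, and let $n>2b$ be an integer. Uniformly for $\kappa_cm-b\ln m\le v\le\infty$,
\[
 D_m(v)=A\,m^{-\gamma}e^{-m^2\F(\kappa_c)}\prod_{j=0}^{n-1}\Big(1+\frac{j!}{\sqrt{2\pi}}(\lambda m)^{-j-\frac12}e^{2(\kappa_cm-v)}\Big)\big(1+o(1)\big).
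\]
\end{theo}

The boundary case $v=\infty$ recovers \eqref{KLNS}.

The only input from the spin chain is the multiple integral formula \eqref{JM} for $\mathbb P$, which we take from \cite{JM,KMT}. In Section \ref{prelim} we transform it into an exact Coulomb gas with five species. Two species carry a complex interaction but are exponentially rare. One species, made of bound pairs, is Dyson's fluid, and the last two screen it. Section \ref{eq} solves the equilibrium problem, and Section \ref{apriori} contains the a priori bounds. The screening gas is evaluated in Section \ref{model} by integrating a differential identity, and the theorems are proved in Section \ref{final}. We do not treat $-1<\Delta<0$, where our representation diverges. Nor do we treat the prefactors for $v=o(m)$ or in the gap between the two theorems.

\section{Coulomb gas analysis - preliminary steps}\label{prelim}

Let $\sh x=\zeta^{-1}\sinh\zeta x$, with $\sh x=x$ if $\zeta=0$, and let $s_0=\sh(i)/i$. Set
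\[
 E(x)=\frac{\sinh\pi x}{\sh x},\qquad G(x)=\frac{\sh^2x}{\sh(x+i)\sh(x-i)},\qquad \sigma(x)=\frac1{2\cosh\frac{\pi x}2},
\]
and $U_-=\frac12\ln G$, $U_+=\ln E+U_-$. For $0\le y<L$, the Fourier transform of $(\ln|\sh(\cdot+iy)|)''$ is $\pi k\cosh((\frac L2-y)k)/\sinh\frac{Lk}2$. Hence
\begin{equation}\label{Apm}
 A_+:=\widehat{U_+''}=\pi k\coth k\,(1+\hat K),\qquad A_-:=-\widehat{U_-}=\frac{\pi}k\tanh\frac k2\,(1+\hat K),
\end{equation}
and $A_+(0)=2A_-(0)=2(\pi-\zeta)$. Also $\hat\sigma=1/\cosh k$ and $\hat\rho_0=1/(2\cosh\frac k2)$. It follows that
\begin{equation}\label{conv}
 \ln E=U_+*\sigma,\qquad \hat W=4\cosh^2\tfrac k2\;\hat\sigma A_- .
\end{equation}
In the first identity the second derivatives agree and the difference vanishes at infinity. We write $\tilde f=f(\cdot+\frac i2)+f(\cdot-\frac i2)$; this multiplies $\hat f$ by $2\cosh\frac k2$. In particular $\tilde\sigma=\sqrt2\cosh\frac{\pi x}2/\cosh\pi x$.

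Let $U$ be a kernel for which $U(x)-c\ln|x|$ is smooth, and let $\mu$ be a measure. We set
\[
 [U](\mu)=\iint U(x-y)\,\d\mu(x)\d\mu(y),\qquad\text{where}\quad U(0):=\lim_{x\to0}\big(U(x)-c\ln|x|\big).
\]
For $n$ particles of one species, $\nu=\sum\delta_{x_j}$ and $\D=\d x_1\cdots\d x_n/(n!(2\pi)^n)$. For several species $\D$ is the product measure.

\subsection{The multiple integral}
After rescaling, and with all contours moved to the real line, the formula of Jimbo and Miwa \cite{JM} and of Kitanine, Maillet and Terras \cite{KMT} states that for $s_j=\pm1$
\begin{equation}\label{JM}
 \mathbb P(s_1,\dots,s_m)=\lim_{\xi\to0}\int_{\R^m}\det\big[\rho_0(\lambda_j-\xi_k)\big]\prod_{k<j}\frac{\sh(\lambda_j-\xi_k-\frac i2s_j)\,\sh(\xi_j-\lambda_k-\frac i2s_k)}{\sh(\xi_j-\xi_k)\,\sh(\lambda_j-\lambda_k-\frac i2(s_j+s_k))}\,\d\lambda .
\end{equation}
Sum over the configurations with $p$ down spins, and symmetrize the variables attached to each value of the spin. The two symmetrized sums are the standard coordinate expressions for the partition functions of the first $p$ and the last $m-p$ rows of the six-vertex model with domain wall boundary conditions. The sum over configurations glues them, and the result is the Izergin determinant \cite{KBI}. This summation is due to Kitanine, Maillet, Slavnov and Terras \cite{KMST2}. With $I(\lambda)=1/(\sh(\lambda+\frac i2)\sh(\lambda-\frac i2))$ and $\lambda_{jk}=\lambda_j-\lambda_k$, it gives
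\begin{equation}\label{sym}
 P_m(p)=\lim_{\xi\to0}\frac1{p!(m-p)!}\int_{\R^m}\frac{\det[\rho_0(\lambda_j-\xi_k)]\,\det[I(\lambda_j-\xi_k)]}{\prod_{j,k}I(\lambda_j-\xi_k)\prod_{j<k}\sh^2\xi_{jk}\,\sh^2\lambda_{jk}}\prod_{j<k,\ s_j=s_k}G(\lambda_{jk})\,\d\lambda ,
\end{equation}
where now $s_j=-1$ for $j\le p$ and $s_j=1$ for $j>p$.

\subsection{Transformation to a gas with five species}
The species are called $x^+,x^-,y^+,y^-$ and $w$. Put
\[
 \Omega=\nu_{x^+}+\nu_{x^-}+\nu_{y^+}+\nu_{y^-}+\sum_j\big(\delta_{w_j+\frac i2}+\delta_{w_j-\frac i2}\big)-m\delta_0 .
\]
In $[\ln E](\Omega)$, a particle $w$ interacts with a real point through $\ln|E(\cdot+\frac i2)|^2$. It interacts with another $w$ through $\ln(E^2|E(\cdot+i)|^2)$, regularized on the diagonal as above.

\begin{prop}\label{gas}
With $q=n_{x^+}+n_{y^+}-n_{x^-}-n_{y^-}$,
\begin{equation}\label{five}
 P_m(p)=\sum\int\exp\Big(\tfrac12[\ln E](\Omega)+\zeta\!\int\! x\,\d\Omega+i\zeta q+\sum_{a\ne w}[U_-](\nu_a)\Big)\prod_{\pm}\prod_{j,k}\frac1{G(x_j^\pm-y_k^\mp\pm i)}\,\D .
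\end{equation}
The sum runs over $n_{x^+}+n_{x^-}+n_w=m-p$ and $n_{y^+}+n_{y^-}+n_w=p$.
\end{prop}

\begin{proof}
The integrand of \eqref{sym} is holomorphic near $\R^m$, so we may lift the variables with $s_j=1$ slightly above the real line. For $\epsilon=\pm1$ and $x=\lambda-\frac{i\epsilon}2$,
\[
 I(\lambda)=\frac1{s_0}\sum_{\epsilon}\frac{i\epsilon\,e^{\zeta(x+i\epsilon)}}{\sh(x+i\epsilon)},\qquad \rho_0(\lambda)=\frac1{2i\epsilon\sinh\pi x}.
\]
Expand $\det[I]$ by linearity in its rows. Both determinants are then of Cauchy type, and the integrand becomes
\[
 \sum_{\epsilon_1,\dots,\epsilon_m}\ \prod_{j<k}E(\xi_{jk})E(x_{jk})G_{jk}\ \prod_j\frac{e^{\zeta(x_j-\xi_j+i\epsilon_j)}}{2s_0\prod_kE(x_j-\xi_k)} .
\]
Here $G_{jk}$ is $G(x_{jk})$, $1$ or $1/G(x_{jk}+i\epsilon_j)$, according as $(s_j,\epsilon_j)$ and $(s_k,\epsilon_k)$ differ in zero, one or two places. Each term is bounded by a polynomial times $\exp(-(\pi-2\zeta)\sum|x_j|)$. So we may set $\xi=0$ and shift the contours term by term.

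We move every $x_j$ to the real line. The only poles that are crossed arise when a variable of type $(1,-1)$, moving down, meets a variable $\lambda_k=w$ of type $(-1,1)$. With $u=\lambda_j-w$, their pair factor is $E(u+i)/G(u)=i\pi s_0/u+\O(1)$. The crossing therefore produces the factor $2\pi^2s_0$ and a bound pair $x_j=w+\frac i2$, $x_k=w-\frac i2$. For such a pair $G_{jl}G_{kl}=1$ for every other $l$, so it creates no further poles. Moving the variables one at a time, we obtain a sum over partial matchings.

Call the unmatched variables $x^\epsilon$ if $s=1$ and $y^\epsilon$ if $s=-1$. Counting the assignments turns $1/(p!(m-p)!)$ into $\prod_a1/n_a!$. The remaining constant is $\pi^{m^2/2}$, times $(2s_0\sqrt\pi)^{-1}$ for each unmatched variable and $\pi/(2s_0)$ for each pair. These are exactly the factors supplied by $\D$ and the diagonal terms in \eqref{five}.
\end{proof}

For two measures $\mu_1,\mu_2$ let $\mu_\pm=\mu_1\pm\mu_2$. For a density $\omega$ of integer mass, define
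\begin{gather}
 \cS_t(\mu)=\tfrac12[U_+](\mu_+)+\tfrac12[U_-](\mu_-)+\zeta\int x\,\d\mu_++t\mu_-(\R),\notag\\
 Z[\omega;t]=\sum_{n_1+n_2=\int\omega}\int e^{\cS_t(\nu_1-\frac\omega2,\,\nu_2-\frac\omega2)}\,\D .\label{Z}
\end{gather}
Let $P^0_m(p)$ be the part of \eqref{five} without $y$-particles. By \eqref{conv}, $\ln E-\sigma*\ln E=\sigma*U_-$, and applying the tilde twice to this function gives $-W$. Completing the square in $\nu_{x^+}+\nu_{x^-}$ therefore yields
\begin{equation}\label{P0}
 P^0_m(p)=\int_{\R^p}e^{-\frac12[W](\nu_w-m\rho_0)}\,Z\big[m\sigma-\tilde\sigma*\nu_w;\,i\zeta\big]\,\D .
\end{equation}

\section{The equilibrium problem}\label{eq}

Let $\rho$ be the minimizer in \eqref{var}, and put $u=\rho_0-\rho$ and $F=W*u$. Let $\Phi(V)$ be the minimum of $\frac12\langle\rho-\rho_0,W*(\rho-\rho_0)\rangle$ over $\rho\ge0$ of mass $V$. Thus $\F(\kappa)=\Phi(V(\kappa))+2\kappa V(\kappa)$.

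\begin{prop}\label{equil}
For $\kappa>0$ the minimizer is unique, $0\le\rho<\rho_0$, and $0<F\le2\kappa$. It vanishes if and only if $\kappa\ge\kappa_c$. For $\kappa<\kappa_c$ we have $\{F=2\kappa\}=[-Q,Q]$ and
\[
 \rho(x)=H(x)\sqrt{Q^2-x^2}\ \mathbf 1_{[-Q,Q]}(x),
\]
with $H$ holomorphic and positive on $[-Q,Q]$. Both $Q$ and $H$ are continuous in $\kappa$, and $V$ is a decreasing homeomorphism of $(0,\kappa_c)$ onto $(0,\frac12)$. Locally uniformly in $\kappa$,
\begin{equation}\label{Taylor}
 \Phi(V+x)=\Phi(V)-2\kappa x+\frac{\pi i}{\tau}x^2+o(x^2),\qquad x\to0 .
\end{equation}
\end{prop}

\begin{proof}
Call a function \emph{bell-shaped} if it is even, positive and decreasing on $(0,\infty)$. Convolution preserves this property, and the inverse Fourier transform of $\sinh ak/\sinh bk$, $0<a<b$, has it. Hence $W=(\delta_0+K)*(-2\ln|\tanh\frac{\pi x}4|)$ is bell-shaped.

The functional in \eqref{var} is strictly convex, and removing mass from $\{W*\rho_0<2\kappa\}$ lowers it. So there is a unique minimizer. It is even and compactly supported, and it is characterized by $F\le2\kappa$ with equality on its support. This identifies $\kappa_c$. For two values $\kappa,\kappa'$ it also gives
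\begin{equation}\label{mono}
 \langle\rho-\rho',W*(\rho-\rho')\rangle\le2(\kappa'-\kappa)(V-V'),
\end{equation}
so $\rho$ is weakly continuous in $\kappa$. Since $W+2\ln|x|$ is real analytic, $\rho$ is a logarithmic equilibrium measure in a real analytic field. By \cite{DKM}, its density is the square root of the positive part of a real analytic function. In particular $F\in C^{1,1/2}$.

The inverse of $W$ does not in general obey a maximum principle, so we split it. Let
\[
 \hat R_1=\frac{k}{2\sinh\frac k2}\,\frac{\sinh((L-2)k/2)}{\sinh((L-1)k/2)},\qquad R_2=2\rho_0*\rho_0*R_1,\qquad J=\frac{\pi}{4\sinh^2\frac{\pi x}2}+R_1 .
\]
These kernels are bell-shaped, $\hat R_1(0)\le1$, and $2\pi/\hat W=k\coth k-\hat R_1+\hat R_2$. Therefore
\begin{equation}\label{split}
 2\pi u=\mathcal LF+g,\quad g=R_2*F,\quad \mathcal Lf(x)=(1-\hat R_1(0))f(x)+\mathrm{p.v.}\!\!\int\!\big(f(x)-f(y)\big)J(x-y)\,\d y .
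\end{equation}
For odd $f$ and $x>0$, the last integral equals
\begin{equation}\label{odd}
 \int_0^\infty\Big[\big(f(x)-f(y)\big)\big(J(x-y)-J(x+y)\big)+2f(x)J(x+y)\Big]\d y .
\end{equation}
Note also that
\[
 \frac{\rho_0(x-y)+\rho_0(x+y)}{\rho_0(x)}=\frac{2\cosh\pi y\,\cosh^2\pi x}{\cosh^2\pi x+\sinh^2\pi y}.
\]
Consequently, whenever $F\ge0$, the ratio $g/\rho_0$ has positive derivative on $(0,\infty)$ and tends to infinity.

We claim that $F'\le0$ on $(0,\infty)$. The set of $\kappa$ for which this holds is closed and contains $[\kappa_c,\infty)$, so it suffices to show that it is open. At such a $\kappa$ we have $g>0$, $g'<0$ on $(0,\infty)$ and $g''(0)<0$. Fix a large $X$. For all nearby $\kappa<\kappa_c$, the function $g$ is still positive and decreasing on $[0,X]$, $g(X)>2\pi\rho_0(X)$, and $\{F=2\kappa\}\subset[-X,X]$.

On $\{F=2\kappa\}$ we have $\mathcal LF\ge0$, so $2\pi\rho_0\ge2\pi u\ge g>0$. Elsewhere $u=\rho_0$. Hence $u>0$ and $F>0$. There is then a unique $x_0\in[0,X]$ with $g(x_0)=2\pi\rho_0(x_0)$, and $\{F=2\kappa\}\subset[-x_0,x_0]$. It follows that $u\ge\rho_0(x_0)$ on $[-x_0,x_0]$, and so
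\[
 F'(x)=\int_0^\infty W'(y)\big(u(x-y)-u(x+y)\big)\d y\le0\qquad\text{for }x\ge x_0 .
\]
On $(0,x_0]$ the function $2\pi\rho_0-g=\rho_0\cdot(2\pi-g/\rho_0)$ has negative derivative. Suppose that $F'|_{(0,\infty)}$ had a positive maximum, necessarily at some $x\in(0,x_0)$. Then $x$ lies outside $\{F=2\kappa\}$, and \eqref{split} gives $\mathcal LF'(x)<0$. This contradicts \eqref{odd} and proves the claim.

Thus $\{F=2\kappa\}$ is an interval $[-Q,Q]$. On $(0,Q)$ we have $\mathcal LF'\ge0$ by \eqref{odd}, so $2\pi\rho'\le(2\pi\rho_0-g)'$. The right side is negative on $(0,Q]$. Hence $\rho>0$ on $(-Q,Q)$, and the usual one-cut formula gives $\rho=H\sqrt{Q^2-x^2}$, with $H$ a contour integral of the analytic field. Moreover $H(Q)\neq0$, since otherwise $\rho'(Q-)=0$.

The support is lower semicontinuous in $\kappa$ and the set $\{F=2\kappa\}$ is upper semicontinuous. So $Q$ and $H$ are continuous. The assertion on $V$ follows from \eqref{mono}, from $\rho\le\rho_0$ and from $\F(\kappa)\le\kappa$. Finally, for any $\rho'\ge0$ of mass $V+x$, the quantity minimized in $\Phi(V+x)$ equals
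\[
 \Phi(V)-2\kappa x+\tfrac12\langle\rho'-\rho,W*(\rho'-\rho)\rangle+\int(2\kappa-F)\rho' .
\]
Taking $\rho'=\rho+x\eta$ with $\eta$ as in \eqref{tau} gives the upper bound in \eqref{Taylor}. Taking for $\rho'$ the minimizer gives the lower bound, because the infimum in \eqref{tau} is continuous in $Q$ by dilation.
\end{proof}

\section{Coulomb gas analysis - a priori bounds}\label{apriori}

Let $r$ be large and $\ell=\frac2\pi\ln r$. The density $r\sigma$ is of order one at $\pm\ell$. For a function or measure $f$ put $\|f\|^2=\int e^{-|k|/4}|\hat f|^2\d k$.

Consider finitely many species with positive integer charges $e=(e_a)$, particle numbers $n_a\le Cr$, and real densities $|\omega_a|\le Cr\sigma$. Let $\mu_a=\nu_a-\omega_a$, $h_a(x)=\mu_a((-\infty,x])$ and $h=\sum e_ah_a$, and assume that $h(\infty)=0$. Set
\[
 \N=\|h\|^2+\sum_a\|\mu_a\|^2+\sum_{\text{all particles}}(|x_j|-\ell)_+ .
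\]

\begin{prop}\label{stab}
Let $U=(U_{ab})$ be a real symmetric matrix of even kernels, with $U_{ab}-2\delta_{ab}\ln|x|$ smooth. Suppose that $U-U_0\,ee^{\mathsf T}$ is integrable for a scalar kernel $U_0$ with $U_0''$ integrable. Suppose also that $\mathsf A=\widehat{U''}$ is positive definite for $k\ne0$, and that
\[
 \mathsf A=2\pi|k|+\O(e^{-|k|/3})\ \text{ at infinity},\qquad \mathsf A\ge M\,ee^{\mathsf T}+ck^2\ \text{ near }0,\qquad M>2|\alpha| .
\]
Then for some $\delta>0$
\[
 \int\exp\Big(\tfrac12[U](\mu)-\alpha\int h+\delta\N\Big)\D\le e^{C\ell}.
\]
\end{prop}

\begin{proof}
Fix $M_1\in(2|\alpha|,M)$. For small $\varepsilon,\delta_1>0$ and a wide Gaussian probability density $g$,
\[
 \mathsf A-2\pi k\tanh\varepsilon k\ \ge\ M_1\hat g^2ee^{\mathsf T}+4\pi\delta_1e^{-|k|/4}(ee^{\mathsf T}+k^2).
\]
Let $U_*=\ln|\tanh\frac{\pi x}{4\varepsilon}|$, so that $\widehat{U_*''}=\pi k\tanh\varepsilon k$, and let $\bar h=g*h$. By Plancherel's formula,
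\[
 \tfrac12[U](\mu)-\alpha\int h\le\sum_a[U_*](\mu_a)-\int\big(\tfrac12M_1\bar h^2+\alpha\bar h\big)-\delta_1\Big(\|h\|^2+\sum_a\|\mu_a\|^2\Big).
\]

There are $\theta<1$ and $\delta_2>0$ such that $\frac12M_1\bar h^2+\alpha\bar h\ge\delta_2|\bar h|$ wherever $|\bar h|\ge\theta$. The charges are positive integers, and the densities have mass $\O(e^{-\pi(y-\ell)/2})$ beyond $y$. Hence $|\bar h|\ge\theta$ between $2\ell$ and $x_{\max}-C$, while $\int|\bar h|=\O(1)$ beyond $\max(x_{\max},\ell)+\ell$. The same holds on the left. So the set $\{|\bar h|<\theta\}$ contributes $\O(\ell)$, and
\[
 \int\big(\tfrac12M_1\bar h^2+\alpha\bar h\big)\ge\delta_2\int|\bar h|-C\ell\ge\delta_2\sum(|x_j|-\ell)_+-C\ell .
\]

The species are now decoupled. Since $U_*\le0$, deleting a particle with $|x_j|>\ell$ lowers $[U_*](\mu_a)$ by at most a constant. Integration over such particles therefore gives a bounded factor. For the others, replace $U_*$ by its periodization with period $10\ell$, which changes $[U_*]$ by $\O(1)$.

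Let $p_j$ and $o_j$ be the integrals of $e^{\pi ijx/5\ell}$ against $\nu_a$ and $\omega_a$, and let $a_j=\tanh(\pi\varepsilon j/5\ell)$. The zero mode is nonpositive, so the remaining integral is at most
\[
 C\,\mathbb E_{\rm CUE}\exp\sum_{j\ge1}\frac{|p_j|^2-a_j|p_j-o_j|^2}{j}.
\]
As $a_j<1$, the integrand is a Gaussian mixture of exponentials of real linear statistics. For real $f$, Szeg\H o's inequality states that the $n\times n$ Toeplitz determinant of $e^f$ is at most $\exp(nf_0+\sum_{j\ge1}j|f_j|^2)$ \cite[Chapter 6]{Si}. We may therefore replace the $p_j$ by independent complex Gaussians with $\mathbb E|p_j|^2=j$. The result is $\prod_ja_j^{-1}=e^{\O(\ell)}$.
\end{proof}

For $y\le-\ell$ we have $|g*h_a(y)|\le|\bar h(y)|+Ce^{\ell-|y|}$. The same bound holds for $g*h_a-\mu_a(\R)$ when $y\ge\ell$. In between, $g*h_a$ varies by at most $C\sqrt\ell\,\|\mu_a\|$. Hence
\begin{equation}\label{poin}
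 \mu_a(\R)^2\le C\ell(1+\N),\qquad\text{and}\qquad \|h_a\|^2\le C\ell^2(1+\N)\ \text{ if }\ \mu_a(\R)=0 .
\end{equation}

\begin{prop}\label{rare}
Let $v=\kappa m>0$. The modulus of the integrand in \eqref{five}, multiplied by $e^{-2vp}$, is at most
\[
 \exp\Big(-m^2\F(\kappa)-\frac v2(n_{y^+}+n_{y^-})-m\sum_j\big(2\kappa-F(w_j)\big)-\delta\|\nu_w-m\rho\|^2\Big)
\]
times a function whose integral is at most $m^C$. The constants $\delta,C$ do not depend on $\kappa$. In particular
\begin{equation}\label{upper}
 D_m(v)\le m^Ce^{-m^2\F(\kappa)} .
\end{equation}
\end{prop}

\begin{proof}
Write $G(x)=1/(1+z)$ with $z\geq0$. Then $|G(x\pm i)|^{-2}=(1+4z\cos^2\zeta)/(1+z)^2$, and so
\[
 -\ln|G(x\pm i)|\le\Upsilon(x):=G(x)(1-G(x)).
\]
The substitution $y=\sh x/s_0$ gives $\int\Upsilon\le\frac\pi2$, and $\Upsilon$ has total variation $1$. Thus $|\hat\Upsilon|\le\min(\frac\pi2,\frac1{|k|})<2A_-$.

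Replace the last product in \eqref{five} by its bound in terms of $\Upsilon$, and drop the phase. The exponent, including $-2vp$, is then a real quadratic function of the five measures. Put $\rho_x=\tilde\sigma*u$, so that $0<\rho_x\le\sigma$. We expand around the densities $\frac m2\rho_x$ for $x^\pm$, $0$ for $y^\pm$, and $m\rho$ for $w$.

At this point the exponent equals $-m^2\F(\kappa)$, and $\ln E*\Omega=-mU_-*\rho_x=m\rho_0*F$ by \eqref{conv}. The first variation is therefore $0$ for $x^\pm$ and $m(F-2\kappa)$ for $w$. For $y^\pm$ it is
\[
 m\big(\rho_0*F+\tfrac12\Upsilon*\rho_x-2\kappa\big).
\]
Here $\rho_0*F\le\kappa$. Taking Fourier transforms, $\pi(\rho_x+K*\rho_x)$ is the convolution of $F$ with the probability density $\pi/(2\cosh^2\pi x)$. Hence $\rho_x\le2\kappa/\pi$, and the variation for $y^\pm$ is at most $-v/2$.

The symbol $\mathsf A$ of the quadratic part is a sum of two matrices. The first is $\hat\sigma A_+\,e(k)e(k)^{\mathsf T}$, where $e(k)=(1,1,1,1,2\cosh\frac k2)$. The second has the block
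\[
 k^2\begin{pmatrix}2A_-&-\hat\Upsilon\\-\hat\Upsilon&2A_-\end{pmatrix}
\]
on each pair $(x^\pm,y^\mp)$. Since $A_+(0)>2\zeta$, Proposition \ref{stab} applies with $e=e(0)$, $\alpha=\zeta$ and $r=m$. There are $\O(m^4)$ choices of the particle numbers, which gives \eqref{upper}.
\end{proof}

\section{Coulomb gas analysis - the model problem}\label{model}

\begin{prop}\label{screen}
Let $\omega$ have integer mass and satisfy $\omega\ge cr\sigma$ on $\R$. Suppose that it is holomorphic in $|\Im x|<\frac13$, with $|\omega-2r\sigma|\le Cre^{-3\pi|x|/2}$ there. Then, uniformly in $\omega$,
\[
 Z[\omega;i\zeta]=A\,(2r)^{-\gamma}\big(1+o(1)\big),\qquad r\to\infty,
\]
where $A>0$ depends only on $\zeta$.
\end{prop}

The proof occupies this section. We use the following conventions.
\begin{itemize}
\item Functions are holomorphic in $|\Im x|<\frac13$, and bounds are meant on every closed substrip.
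\item A quantity is \emph{negligible} if it is $\O(\exp(-\ell^j))$ for every $j$. The sign $\simeq$ means equality up to such a quantity.
\item With $d=\ell^{2/3}$, a function is \emph{admissible} if it is bounded by $\ell^C\exp(-ce^{4(|\Re x|-\ell+d)})$. Two examples are the cutoff $\chi=\exp(-2e^{-4(\ell-d)}\cosh4x)$ and the probability density $\beta$ proportional to $e^{-\cosh4x}$.
\item A \emph{background} is a pair $\omega=(\omega_1,\omega_2)$ with integer masses, such that $\omega_a\ge cr\sigma$ on $\R$, $|\omega_a|\le Cr|\sigma|$, and $\omega_a/r-\sigma$ is admissible. The masses are the particle numbers.
\item A polynomial of degree at most two in $(h_1,h_2)$ is \emph{tame} if its constant term and its kernels are bounded by $\ell^C$.
\item $\Re t$ is bounded and $|t|\le\ell^C$.
\end{itemize}
Let $e_z(x)=e^{-(z-x)^2}/(2\pi i(z-x))$, and let $\Gamma_y$ be the boundary of the strip $|\Im z|<y$. Every bounded holomorphic $f$ satisfies $f=\int_{\Gamma_y}f(z)e_z\,\d z$.

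Proposition \ref{stab} applies to $\cS_0$, and by \eqref{poin} its conclusion also holds for $\Re\cS_t$. It applies as well to the one-species action
\[
 \cS^0(\mu)=\big[\ln|\sinh\tfrac{\pi x}2|\big](\mu)-\frac\pi2\int x\,\d\mu,\qquad\text{whose symbol is}\quad A_0=2\pi k\coth k .
\]
For two neutral species, $\cS^0$ and $\N^0$ denote the sums of the one-species quantities. By \eqref{poin}, $\N^0\le C\ell^2(1+\N)$.

\subsection{Change of background}
The action $\cS^0$ is exactly solvable. Put $\tan\frac\vartheta2=e^{\pi x/2}$, so that $\sigma\,\d x=\d\vartheta/\pi$. Let $\omega$ be a complex density with distribution function $N=\frac1\pi(n\vartheta+\sum_j\varphi_j\sin j\vartheta)$, where the sum is smooth on the circle. Then
\begin{equation}\label{BO}
 \int e^{\cS^0(\nu-\omega)}\D=\det(I+\mathsf H)_{\ell^2(\mathbb Z_{\ge0})},\qquad \mathsf H_{jk}=\frac1\pi\int_0^\pi\cos\big(2\pi N+(j+k+1)\vartheta\big)\d\vartheta .
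\end{equation}
Indeed, on neutral measures the kernel of $\cS^0$ may be replaced by $\ln|2\cos\vartheta-2\cos\vartheta'|$, and $-\frac\pi2x=\ln\cot\frac\vartheta2$. So the left side equals
\[
 \exp\Big(-\tfrac12\sum j\varphi_j^2-\sum\varphi_{2j+1}\Big)\det[a_{j-k}+a_{j+k+1}]_{j,k=0}^{n-1},\qquad a=\exp\Big(2\sum\varphi_j\cos j\vartheta\Big).
\]
That this equals $\det(I+\mathsf H)$ is the Geronimo--Case--Borodin--Okounkov identity in the form of Basor and Ehrhardt \cite[Proposition 4.1, case (I)]{BE}.

\begin{prop}\label{key}
Let $\omega,\omega'$ be backgrounds. Let $\eta,\eta'$ be pairs of complex admissible functions with $\int\eta_a=0$ and $\int(\eta_1'+\eta_2')=0$. Let $\Psi$ be tame, and put $\Xi(\mu)=\Psi(\mu)e^{\cS_t(\mu+\eta')}$. Then
\[
 \int\Xi(\nu-\omega-\eta)\,\D\simeq\int\Xi(\nu-\omega')\,\D .
\]
\end{prop}

\begin{proof}
For a functional $\Xi$, let $\mathcal I[\Xi]$ be the difference of the two sides.

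Consider first one species. Let $f=\sum_{l\le j}c_le_{z_l}$, with $z_l\in\Gamma_{1/4}$ and $|c_l|\le1/j$. The function $\psi=A_0^{-1}f$ is bounded in $L^1\cap L^\infty$ on the lines $|\Im x|\le\frac15$. It is a smooth odd function of $\vartheta$, because the potential of $\psi'$ is a primitive of $\pm f$, which is flat at $\vartheta=0,\pi$. Moreover
\[
 \cS^0(\mu)+\int fh=\cS^0(\mu-\psi')-\cS^0(-\psi').
\]
Thus the integral of $e^{\cS^0+\int fh}$ is a bounded factor, independent of the background, times \eqref{BO} with $N+\psi$ in place of $N$.

In $\mathsf H$, write the cosine as two exponentials, subtract $1$ from $e^{\pm2\pi i(N+\psi)}$, and move the two integrals to the lines $\Im x=\pm y$ with $y>0$ small. The matrix $(z^{j+k})$ has trace norm $(1-|z|^2)^{-1}$, and $|\Im\vartheta|\asymp|\vartheta'(x)|$ on these lines. So trace norms are bounded by $L^1(\d x)$ norms of $e^{\pm2\pi i(N+\psi)}-1$.

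For $|\Re x|\le\ell-\frac d2$ we have $|e^{\pm2\pi iN}|\le\exp(\ell^C-ce^{\pi d/4})$, which is negligible. For larger $|\Re x|$, the functions $N$ of the two backgrounds agree modulo integers up to a negligible integrable error. Hence the two operators $\mathsf H$ have trace norms $\O(\ell)$ and a negligible difference, and $\mathcal I[e^{\cS^0+\int fh}]\simeq0$. By Cauchy's estimate in the $c_l$, for two species and every fixed $C$,
\begin{equation}\label{mom}
 \mathcal I\Big[e^{\cS^0}\prod_{l\le j}\int e_{z_l}h_{a_l}\Big]\simeq0\qquad\text{uniformly for }j\le\ell^C,\ z_l\in\Gamma_{1/4}.
\end{equation}

Now let $\mathcal Q=\cS_t(\cdot+\eta')-\cS^0$. The logarithmic singularities cancel, and the symbol of $\mathcal Q$ is $\O(e^{-|k|/2})$. So $\mathcal Q$ is tame, and
\[
 |\mathcal Q|\le\ell^C(1+\N^0),\qquad|\Im\mathcal Q|\le\ell^C(1+\N^0)^{1/2},
\]
where $\N^0$ refers to the real background. Admissible shifts change $\cS_t$ and $\cS^0$ by at most $\ell^C(1+\N^0)^{1/2}$. Tame polynomials are bounded by $r^C(1+\N^0)^2$. Apply Proposition \ref{stab} to both actions. It shows that
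\[
 \mathcal G(z)=\mathcal I\big[\Psi e^{\cS^0+z\mathcal Q}\big]
\]
is holomorphic and bounded by $\exp(\ell^C)$ in a disk $|z-\frac12|<\frac12+\ell^{-C}$.

The Taylor coefficients of $\mathcal G$ at $0$ are negligible up to any order $J=\ell^{C'}$. To see this, represent the kernels of $\Psi$ and $\mathcal Q$ by integrals of the $e_z$, and use \eqref{mom} for $|\Re z|\le r$. The rest of the contour contributes $\O(e^{-cr})$ unless a particle lies beyond $\pm r/2$, and that event has weight $\O(e^{-cr})$. By the Schwarz lemma,
\[
 |\mathcal G(1)|\le2\exp(\ell^C)(1-c\ell^{-2C})^J+\text{negligible}.
\]
Since $C'$ is arbitrary, $\mathcal G(1)\simeq0$.
\end{proof}

\subsection{A continuous charge}
For real $r$ take $n=\lfloor r\rfloor$ particles of each species. For $q\in\R$ let
\[
 \mu_{1,2}=\nu_{1,2}-r\sigma-\big(n-r\mp\tfrac q2\big)\beta,\qquad
 \langle\Psi\rangle_t=\frac12\int_\R\d q\int\Psi\,e^{\cS_t(\mu)}\D,\qquad Y_r(t)=\langle1\rangle_t .
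\]
Thus $\mu_-(\R)=q$, and $\Re\cS_t=\Re\cS_t|_{q=0}-cq^2+\O(r|q|)$. Values $|q|>Cr$ are therefore harmless, and for real $t$
\begin{equation}\label{budget}
 \langle e^{\delta\N}\rangle_t\le e^{C\ell},\qquad Y_r(t)\ge e^{-C\ell}.
\end{equation}
For the second bound, note that $e^{\cS^0(\nu-n\sigma)}\D$ is a probability measure by \eqref{BO}. Under it $\N^0$ has mean $\O(\ell)$ by Proposition \ref{stab}. For $|q|\le1$ the two actions differ by $\O(\ell+\N^0)$, and Jensen's inequality applies. By Proposition \ref{key}, the jumps of $Y_r$ at integers $r$ are negligible.

Put $\phi_+=h_1+h_2$, $\phi_-=\mu_-$, $t_+=-\zeta$ and $t_-=t$. Let $\bar\phi_\pm=\phi_\pm-t_\pm/A_\pm(0)$, and write $\phi(f)=\int f\phi$. For admissible $\psi_\pm$, and a polynomial $\Psi$ in $\phi$ with tame kernels,
\begin{equation}\label{shift}
 \langle\Psi\rangle_t\simeq\Big\langle\Psi(\phi+\psi)\exp\sum_\pm\Big(-\bar\phi_\pm(A_\pm\psi_\pm)-\tfrac12\int\psi_\pm A_\pm\psi_\pm\Big)\Big\rangle_t .
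\end{equation}
Indeed, the right side is obtained by shifting $\phi$ to $\phi+\psi$ in the integrand. This shift consists of a complex translation of $q$, which leaves the Gaussian $q$-integral unchanged, and of a shift covered by Proposition \ref{key}. Values of $|q|$ above a large power of $\ell$ are discarded by \eqref{poin}.

For $t=a+i\theta$ choose $\psi_+=0$ and $\psi_-=i\theta\chi/A_-(0)$, in the spirit of \cite{MS}. Since $U_-\le0$, we have $A_-\le A_-(0)$. Hence
\begin{equation}\label{phase}
 |\langle\Psi\rangle_{a+i\theta}|\le\exp\Big(-\frac{\theta^2(\ell-2d)}{\pi-\zeta}\Big)\big\langle|\Psi(\phi+\psi)|\big\rangle_a+\text{negligible}.
\end{equation}

\subsection{The logarithmic $r$-derivative}
Set $\gamma(t)=\frac1{12}-\frac{5\zeta^2+6t^2}{3\pi(\pi-\zeta)}$, so that $\gamma(i\zeta)=\gamma$.

\begin{prop}\label{ODE}
If $\zeta>0$, there is an entire function $\mathcal B$, with $\mathcal B(0)>0$, such that locally uniformly in $t$
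\[
 r^{\gamma(t)}Y_r(t)=\mathcal B(t)+\O(r^{-c}).
\]
If $\zeta=0$, then $r^{1/12}Y_r(0)$ tends to a limit $\mathcal B(0)>0$.
\end{prop}

\begin{proof}
\emph{The differential identity.} Let $X=\sigma^{-1}\int_{-\infty}^x(\beta-\sigma)$. This function is holomorphic in $|\Im x|<\frac\pi8$, its derivative decays exponentially, and $X(\pm\infty)=\pm\frac2\pi$. We have $r\partial_r\mu_a=(rX\sigma)'$.

The integral of $\sum_j\partial_{x_j}(X(x_j)e^{\cS_t})$ vanishes. So $r\partial_r$ acts as the flow of $X$ applied to all of $\mu$, except for a variation of the backgrounds in the direction $(X\beta)'$. That variation is negligible by Proposition \ref{key} and Cauchy's estimate. Therefore
\[
 r\partial_rY_r(t)\simeq\langle\mathcal T\rangle_t,\qquad \mathcal T=\frac12\sum_\pm\iint T_\pm(x,y)\phi_\pm(x)\phi_\pm(y)+t_+\phi_+(X'),
\]
where
\[
 T_-=U_-'(x-y)\big(X(x)-X(y)\big),\qquad T_+=\partial_x\partial_y\big[U_+'(x-y)\big(X(x)-X(y)\big)\big].
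\]
The diagonal terms account for the Jacobian $\sum X'(x_j)$. The kernels are holomorphic, and
\[
 |T_\pm(x,y)|\le C\Lambda_0(x)\Lambda_0(y),\qquad \Lambda_0=e^{-c|x|}\ \ (\zeta>0),\qquad \Lambda_0=(1+|x|)^{-3/2}\ \ (\zeta=0).
\]

\emph{The Gaussian value.} Let $a_+=A_+/\pi|k|$ and $a_-=|k|A_-/\pi$. The integrals $\int T_\pm(y+x,y)\d y$ equal $-\frac4\pi(xU_+')''$ and $\frac4\pi xU_-'$. Their Fourier transforms are $\frac4\pi A_\pm\,ka_\pm'/a_\pm$. For Gaussian fields with means $t_\pm/A_\pm(0)$ and covariances $A_\pm^{-1}$, the expectation of $\mathcal T$ is thus
\begin{equation}\label{gauss}
 \frac4\pi\Big(-\frac1{2\pi}\int_0^\infty\ln(a_+a_-)\,\d k+\sum_\pm\frac{t_\pm^2}{2A_\pm(0)}\Big)=-\gamma(t).
\end{equation}
Here we used $a_+a_-=(1+e^{-2k})(1-e^{-(L-1)k})^2(1-e^{-Lk})^{-2}$, whose logarithm has integral $\frac{\pi^2}{24}-\frac{\pi\zeta^2}{3(\pi-\zeta)}$.

\emph{The remainder.} Drop the index $\pm$, and let $R=A(1-\chi)A^{-1}$. Differentiating \eqref{shift} in the direction $\psi=\chi A^{-1}f$ gives
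\[
 \big\langle\bar\phi(f-Rf)\,\Psi\big\rangle_t\simeq\langle\partial_\psi\Psi\rangle_t .
\]
It follows that $\langle\bar\phi(f)\rangle_t\simeq\langle\bar\phi(Rf)\rangle_t$ and
\[
 \langle\bar\phi(f)\bar\phi(g)\rangle_t\simeq Y_r(t)\int\big(fA^{-1}g-Rf\,A^{-1}Rg\big)+\langle\bar\phi(Rf)\bar\phi(Rg)\rangle_t .
\]
Expand $\mathcal T$ in $\bar\phi$, and represent its kernels by integrals of the $e_z$ over $\Gamma_{1/3}$. With \eqref{gauss} we obtain
\begin{equation}\label{rem}
 r\partial_rY_r(t)\simeq-\gamma(t)Y_r(t)+\langle\Psi\rangle_t,
\end{equation}
where $\Psi$ collects the terms containing $R$.

The symbols $A^{\pm1}/(1+k^2)^2$ are Fourier transforms of functions bounded by $C\Lambda_1$. Here $\Lambda_1=e^{-c|x|}$ if $\zeta>0$, by analyticity, and $\Lambda_1=(1+|x|)^{-2}$ if $\zeta=0$, because of the corner at $k=0$. Using Cauchy's estimates for four derivatives, and decreasing $c$ in $\Lambda_0$ if necessary, we get
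\[
 \int_{\Gamma_{1/3}}\Lambda_0(z)|Re_z|\,|\d z|\le C\Lambda,\qquad \Lambda=\Lambda_1*\big(\Lambda_0\min(1,e^{4(|x|-\ell+d)})\big).
\]
Let $M(x)$ be the sum of the four numbers $|\phi_\pm(e_{x\pm i/4})|$. By Plancherel's formula, $\int M^2$ and $\sup M^2$ are $\O(\N)$.

\emph{The case $\zeta>0$.} Now $\int\Lambda\le r^{-c}$. So $|\Psi|\le r^{-c}(1+\N)$, also after the shift in \eqref{phase}. For real $t$, \eqref{budget} and \eqref{rem} give $r\partial_r\ln Y_r=-\gamma(t)+\O(r^{-c})$, and hence $\mathcal B(t)>0$. For complex $t$, \eqref{phase} then gives $\langle\Psi\rangle_t=\O(|r^{-\gamma(t)}|r^{-c})$, since $e^{Cd}=r^{o(1)}$. Integration of \eqref{rem} proves the claim.

\emph{The case $\zeta=t=0$.} Now $|\Psi|\le C(\int\Lambda M)^2+C\int\Lambda^2$, and
\[
 \int\Lambda^2\le C\ell^{-2},\qquad \Lambda(x)\le\frac{C\ell^{-3/2}}{1+(\ell-d-|x|)_+}.
\]
We claim that under the probability $\langle\cdot\rangle_0/Y_r(0)$, all particles lie in $|x|\le\ell+3d$ except on an event of probability $\O(e^{-cd})$. When they do, the integral of $M$ over $|x|>\ell+4d$ is $\O((1+\N)^{1/2})$, and so $(\int\Lambda M)^2\le Cd\ell^{-3}(1+\N)$. On the exceptional event use $|\Psi|\le C\ell^{-2}(1+\N)$. By \eqref{budget},
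\[
 r\partial_r\ln Y_r(0)=-\tfrac1{12}+\O(\ell^{-4/3}),
\]
and the error is integrable against $\d r/r$.

To prove the claim we may assume $\N\le C\ell$, by \eqref{budget}. Then $\O(\sqrt\ell)$ particles lie beyond $\ell$. Suppose that a particle of species $a$ sits at $x>\ell+3d$, and let $\mu'$ be $\mu$ without it. Both $(U_+-\ln|\sinh\pi x|)'$ and $U_--\ln|\tanh\pi x|$ are square integrable on horizontal lines in the strip. So if the particle is placed at $y\in[\ell+d,x]$, the action is, up to a term independent of $y$,
\[
 2\big(\ln|\tanh\pi\cdot|*\mu_a'\big)(y)+\big(\ln\cosh\pi\cdot*\,\mu_+'\big)(y)+\O(\sqrt\ell+\ln x).
\]
The first term is bounded above, and it is at least $-C\sqrt\ell$ when $y$ is at distance at least one from the other particles. The second term has derivative at most $-2$, since $\mu_+'(\R)=-1$.

Hence the weight at $x$ is at most $e^{-(x-\ell-2d)}$ times the integral of the weight over $y\in[\ell+d,\ell+2d]$. Integrate over $x$ and sum over the particles. The resulting probability is at most $e^{-d}$ times the expected number of particles beyond $\ell$, which is $\O(\sqrt\ell)$. The left side is symmetric.
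\end{proof}

\subsection{Proof of Proposition \ref{screen}}
Suppose first that $\omega/2r-\sigma$ is admissible. In \eqref{Z}, the term with $n_1-n_2=q$ has the background $\frac12(\omega\pm q\beta)$ and the shift $\eta'=\pm\frac q2\beta$. Large $q$ are discarded by \eqref{poin}. For the others, Proposition \ref{key} replaces the background by $r\sigma+(n-r)\beta$. Poisson summation over $q\equiv\int\omega\pmod2$ then gives
\[
 Z[\omega;t]\simeq\sum_{j\in\mathbb Z}(-1)^{j\int\omega}\,Y_r(t+i\pi j).
\]
Let $t=i\theta$ with $|\theta|<\frac\pi2$, and $\theta=0$ if $\zeta=0$. The terms with $j\neq0$ are smaller than $r^{-\gamma(i\theta)}$ by a power of $r$. This follows from \eqref{phase} for $|j|\le\ell$, and from the bound $e^{-cj^2}Y_r(0)$ on the Gaussian $q$-integral for $|j|>\ell$. Therefore
\begin{equation}\label{Zas}
 Z[\omega;i\theta]=r^{-\gamma(i\theta)}\big(\mathcal B(i\theta)+o(1)\big),
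\end{equation}
and the error is $\O(r^{-c(\theta)})$ if $\zeta>0$.

For general $\omega$, subtract $\eta=(1-\chi)(\omega-2r\sigma)-c_0\beta$, where $c_0$ is chosen so that $\int\eta=0$. Then $\omega-\eta$ is of the previous type, and $|\eta|\le Cr^{-3/2}e^{-|x|/2}$. The action changes by $\O(r^{-3/2}(1+\N)^{1/2})$, so $Z$ changes by $\O(\ell r^{-3/2-\gamma(0)})$. Since $\gamma-\gamma(0)<1$, formula \eqref{Zas} remains valid at $\theta=\zeta$.

It remains to show that $A=2^\gamma\mathcal B(i\zeta)$ is positive when $\zeta>0$. Take $\omega=n\sigma$ and fix the positions of all $n$ particles. The sum over their species is a positive multiple of
\[
 \sum_{I\subset\{1,\dots,n\}}e^{i\theta(2|I|-n)}\det\mathsf M_I\det\mathsf M_{I^c},\qquad \mathsf M_{jk}=\frac{\sh i}{\sh(x_j-x_k+i)},
\]
because the principal minors are $\det\mathsf M_I=\prod_{j<k\in I}G(x_{jk})$. The matrix $\mathsf M$ is Hermitian with positive principal minors, hence positive definite. For such a matrix, the polynomial $\sum_Iz^{|I|}\det\mathsf M_I\det\mathsf M_{I^c}$ has only real zeros, by a theorem of Borcea and Br\"and\'en \cite{BB}. It is palindromic with positive coefficients. So the sum is a positive multiple of a product of factors $\cos2\theta+c_j$, $c_j\ge1$, and possibly $\cos\theta$.

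Thus $Z[n\sigma;i\theta]$ is nonnegative and nonincreasing for $0\le\theta\le\frac\pi2$. Suppose that $\mathcal B(i\zeta)=0$. Then $Z[n\sigma;i\theta]=\O(r^{-\gamma-c})$ for all $\theta\in[\zeta,\frac\pi2]$. By \eqref{Zas}, $\mathcal B(i\theta)$ then vanishes for all $\theta$ slightly larger than $\zeta$. This is impossible, since $\mathcal B$ is entire and $\mathcal B(0)>0$. \qed

\section{Proof of Theorems \ref{theo1} and \ref{theo2}}\label{final}

\subsection{Derivation of \eqref{local}}
Let $p=mV(\kappa)$ and $\mu=\nu_w-m\rho$. Then
\[
 -\tfrac12[W](\nu_w-m\rho_0)=-m^2\Phi(V)-\tfrac12[W](\mu)-m\sum_j\big(2\kappa-F(w_j)\big).
\]
By Proposition \ref{rare}, we may replace $P_m(p)$ by \eqref{P0}, confine the $w_j$ to any fixed neighborhood of $[-Q,Q]$, and assume that $\|\mu\|\le\ln m$. The error is $e^{-m^2\Phi(V)}\O(m^{-j})$ for every $j$.

For the remaining configurations $\mu/m\to0$ weakly. So $\omega=m\sigma-\tilde\sigma*\nu_w$ equals $m\rho_x+o(m)\sigma$ on $\R$, and this is at least $cm\sigma$. As $\Re x\to\pm\infty$,
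\[
 \omega(x)=r_\pm e^{\mp\pi x/2}+\O\big(me^{-3\pi|x|/2}\big),\qquad r_\pm=m-\sqrt2\sum_je^{\pm\pi w_j/2}.
\]
Here $r_\pm\sim m\varrho$, with $\varrho=\sqrt2\int e^{\pi x/2}u(x)\,\d x>0$. Since $Z$ is invariant under translations of $\omega$, Proposition \ref{screen} applies with $2r=\sqrt{r_+r_-}$. It gives $Z[\omega;i\zeta]\sim A(m\varrho)^{-\gamma}$.

We compare the $w$-integral with GUE by a change of variables, as in \cite{Sh}. Let $\varphi$ be the increasing map that carries the semicircle law $\rho_{sc}$ on $[-2,2]$ to $\rho/V$. Since $H>0$, it extends conformally to a neighborhood of an interval $I=[-2-\varepsilon,2+\varepsilon]$, continuously in $\kappa$.

To the right of $Q$ we have $-F'=2\pi H\sqrt{x^2-Q^2}$. By analytic continuation, $m(2\kappa-F\circ\varphi)$ is therefore exactly the effective potential of the $p\times p$ GUE with weight $e^{-px^2/2}$. Put $w_j=\varphi(x_j)$, $\mu'=\sum\delta_{x_j}-p\rho_{sc}$, and
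\[
 \mathcal X_\kappa=-\iint\Big(\tfrac12W\big(\varphi(x)-\varphi(y)\big)+\ln|x-y|\Big)\d\mu'(x)\d\mu'(y).
\]
The kernel is holomorphic, and its diagonal absorbs the Jacobian. Hence
\[
 \int_{\varphi(I)^p}e^{-\frac12[W](\mu)-m\sum(2\kappa-F(w_j))}\D=\frac{e^{3p^2/4}\prod_{j<p}j!}{(2\pi)^{p/2}p^{p^2/2}}\ \mathbb E_{\rm GUE}\big[e^{\mathcal X_\kappa};\ \text{all }x_j\in I\big].
\]
The prefactor is asymptotic to $c_*p^{-1/12}$, where $\ln c_*$ is the derivative of the Riemann zeta function at $-1$. By Johansson's central limit theorem \cite{Jo}, $\mathcal X_\kappa$ converges in law to a quadratic form $\mathcal X_\kappa^\infty$ in a Gaussian field. This also holds along sequences $\kappa\to\kappa_0$.

We need uniform integrability. Let $\mathcal Y=\oint|\int\frac{\d\mu'(x)}{z-x}|^2|\d z|$, on a contour close to $I$. Then $|\mathcal X_\kappa|\le C\mathcal Y$, and $\mathcal X_\kappa\le\mathcal X_{\kappa_0}+\varepsilon'\mathcal Y$ for $\kappa$ near $\kappa_0$. Let $\mathbb E'$ refer to GUE restricted to $I$ and tilted by $e^{\mathcal X'}$, where $\mathcal X'=\mathcal X_{\kappa_0}+2\varepsilon'\mathcal Y$.

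This is a mean field model with a fixed holomorphic two-body interaction. Its energy is strictly convex for small $\varepsilon'$, since $\hat W\ge c/(1+|k|)$. Its equilibrium measure is $\rho_{sc}$, which is one-cut and off-critical. For such models, the mean and variance of $\int\frac{\d\mu'(x)}{z-x}$ are bounded in $p$, locally uniformly off $I$ \cite{BGK}. So $\mathbb E'\mathcal Y\le C$, and by Jensen's inequality
\[
 \mathbb E_{\rm GUE}\big[e^{\mathcal X'};\ \text{all }x_j\in I\big]\le\big(\mathbb E'e^{-\mathcal X'}\big)^{-1}\le e^{\mathbb E'\mathcal X'}\le C .
\]
This gives uniform integrability. In particular, the condition $\|\mu\|\le\ln m$, whose GUE probability tends to one, does not affect the limit. We obtain \eqref{local} with the continuous positive function
\begin{equation}\label{B}
 B(\kappa)=A\,c_*\sqrt{-i\tau}\ \varrho^{-\gamma}\,V^{-\frac1{12}}\ \mathbb E\,e^{\mathcal X^\infty_\kappa}.
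\end{equation}
The identity $P_m(p)=P_m(m-p)$ is the spin flip symmetry.

\subsection{Summation over $p$}
We have $\F'=2V$. Applying \eqref{upper} at values slightly above and below $\kappa$, we see that the terms of $D_m(v)$ with $|p-mV|>\varepsilon m$ contribute $\O(e^{-m^2\F(\kappa)-cm^2})$. For the other terms we use \eqref{local} and \eqref{Taylor}. By dominated convergence,
\[
 D_m(v)=\frac{B(\kappa)}{\sqrt{-i\tau}}\,m^{-\gamma-\frac1{12}}e^{-m^2\F(\kappa)}\sum_{p\in\mathbb Z}e^{-\frac{\pi i}\tau(p-mV)^2}\big(1+o(1)\big).
\]
The sum equals $\sqrt{-i\tau}\,\theta_3(mV|\tau)$ by Poisson summation. This proves \eqref{main} and Theorem \ref{theo1}. \qed

\subsection{The Stokes lines}
Fix $p$, and apply Proposition \ref{rare} with $\kappa=\kappa_c$, for which $\rho=0$. As before, we may use \eqref{P0} with all $|w_j|\le1$, and there $Z\sim Am^{-\gamma}$. The function $W*\rho_0$ has a unique, nondegenerate maximum $2\kappa_c$ at $0$. Laplace's method and the GUE normalization give
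\begin{equation}\label{fixedp}
 P_m(p)\sim A\,m^{-\gamma}e^{-m^2\F(\kappa_c)}\prod_{j=0}^{p-1}\frac{j!}{\sqrt{2\pi}}(\lambda m)^{-j-\frac12}e^{2\kappa_cm}.
\end{equation}

To control large $p$, note that every $\rho\ge0$ of mass $V\le\frac12$ satisfies
\[
 \tfrac12\langle\rho,W*\rho\rangle+\int(2\kappa_c-W*\rho_0)\,\rho\ \ge\ cV^2\ln\frac1V .
\]
Indeed, use the first term if half of the mass lies in $|x|\le V^{1/4}$, and the second term otherwise. Hence $\F(\kappa_c-\varepsilon)\ge\F(\kappa_c)-C\varepsilon^2/\ln\frac1\varepsilon$. By \eqref{upper} at $v'=\kappa_cm-(b+1)\ln m$,
\[
 \sum_{p>p_0}e^{-2vp}P_m(p)\le m^{-2p_0}D_m(v')\le m^{C-2p_0}e^{-m^2\F(\kappa_c)} .
\]
For a large fixed $p_0$ this is $o(P_m(0))$.

Let $z_j=\frac{j!}{\sqrt{2\pi}}(\lambda m)^{-j-1/2}e^{2(\kappa_cm-v)}$. By \eqref{fixedp},
\[
 D_m(v)\sim P_m(0)\sum_{p\le p_0}z_0\cdots z_{p-1}.
\]
Since $z_{j+1}=\O(z_j/m)$ and $z_n=o(1)$, the sum is asymptotic to $\prod_{j<n}(1+z_j)$. This proves Theorem \ref{theo2}. \qed

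\end{document}
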